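# Optimality of the Craig–Simon bound in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Craig and Simon proved that the density of states of a bounded ergodic Schrödinger operator on $\mathbb Z^d$ gives mass $O(1/\log(1/\delta))$ to intervals of length $\delta$. We show that this is optimal in every dimension. At any prescribed energy of the free spectrum, a modulus of continuity is exceeded by some arbitrarily weak ergodic potential if and only if it satisfies Dini's condition. For $d\ge2$ we also construct arbitrarily small limit-periodic potentials for which the $O$ cannot be replaced by $o$. Finally, we determine the best constant at large coupling up to a bounded error.

## 1. Introduction and main results

This paper deals with the *optimality problem* for the continuity of the density of states. On $\ell^2(\mathbb Z^d)$, with standard basis $(e_x)$, consider
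$$H=\Delta+V,\qquad (\Delta u)(x)=\sum_{|y-x|=1}u(y),$$
where $V$ is an *ergodic potential*, that is, a bounded, real, stationary and ergodic random field. Periodic potentials and their uniform limits, called limit-periodic, are included through the Haar measure on their hulls. The density of states is the probability measure $\nu$ given by $\int\varphi\,d\nu=\mathbb E\langle e_0,\varphi(H)e_0\rangle$. We abbreviate
$$\nu(E,\delta):=\nu([E-\delta,E+\delta]).$$
Craig and Simon [CS] proved that
$$\int\log|E-x|\,d\nu(x)\ge0,\qquad E\in\mathbb R,\tag{1}$$
and deduced the log-Hölder bound
$$\nu(E,\delta)\le\frac{C}{\log(1/\delta)},\qquad 0<\delta\le\tfrac12,\tag{2}$$
with $C=C(d,\|V\|_\infty)$. Bourgain and Klein [BK] extended (2) to arbitrary bounded potentials. The problem is whether (2) can be improved.

For $d=1$, Craig [C] excluded an improvement by a factor $(\log\log(1/\delta))^{-\beta}$ with $\beta>1$. Gan and Krüger [GK], building on Avila [A], excluded any prescribed factor tending to zero.

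These examples consist of localized states that are far enough apart for their interaction to be smaller than $\delta$. In dimension $d$ this costs a cube of side $\log(1/\delta)$ per state, so it produces a mass of only $(\log(1/\delta))^{-d}$. Sums of one-dimensional examples, as used in [DFG] to construct thin spectra, guarantee the same power. To our knowledge, the optimal exponent for $d\ge2$ was only known to lie between $1$ and $d$.

We show that it equals $1$. This requires about $L^{d-1}$ eigenvalues in a cube of side $L$ to agree up to $e^{-cL}$, even though the corresponding states are much closer to each other than $L$. Our main tool is a *counterterm*. We prescribe one-dimensional levels exponentially close to an arithmetic progression, and correct the potential so that they become exact eigenvalues. Their $d$-fold sums then have the required multiplicity.

Counterterms of this kind come from classical perturbation theory [M, E]. Craig [C] and Pöschel [P1] introduced them for lattice operators at large coupling. We need a version for operator pencils, which also applies at weak coupling and whose smallness threshold is uniform in the prescribed levels.

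### 1.1. Main results

A potential is *separable* if it has the form $w_1(x_1)+\dots+w_d(x_d)$. In the first two theorems, $W$ is a separable periodic potential on $\mathbb Z^d$, $E_0$ is any point of the spectrum of $\Delta+W$, and $\varepsilon>0$ is arbitrary. The basic case is $W=0$, $E_0\in[-2d,2d]$.

The first result characterizes how singular $\nu$ can be at one energy.

**Theorem 1.** *Let $d\ge1$ and let $m:(0,1)\to(0,\infty)$ be nondecreasing. The following are equivalent.*

1. *$\displaystyle\int_0^{1/2}m(\delta)\,\frac{d\delta}{\delta}<\infty$.*
2. *There is an ergodic potential, each realization of which is uniformly within $\varepsilon$ of a translate of $W$, such that $\nu(E_0,\delta)\ge m(\delta)$ for all sufficiently small $\delta$.*

The next result gives limit-periodic examples.

**Theorem 2.** *Let $d\ge1$ and let $h:(0,1)\to(0,\infty)$ satisfy $\liminf_{\delta\to0}h(\delta)\log(1/\delta)=0$. Consider the property*
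$$\limsup_{\delta\to0}\frac{\nu(E,\delta)}{h(\delta)}=\infty.\tag{3}$$

*(a) There is a limit-periodic $V$ with $\|V-W\|_\infty\le\varepsilon$ for which (3) holds at $E=E_0$.*

*(b) There is a limit-periodic $V$ with $\|V\|_\infty\le Cd$, where $C$ is absolute, for which (3) holds at $\nu$-almost every $E$.*

At a fixed energy, (1) forces $\nu(E,\delta)=o(1/\log(1/\delta))$, so the loss in Theorem 2 is unavoidable. It disappears if the energy may move with the scale.

**Theorem 3.** *For every $d\ge2$ and $\lambda>0$ there is a limit-periodic $V$ on $\mathbb Z^d$ with $\|V\|_\infty\le\lambda$ and*
$$\limsup_{\delta\to0}\ \log(1/\delta)\,\sup_E\nu(E,\delta)>0.$$

Finally, let $\mathcal M_d(\lambda,\delta)$ be the supremum of $\nu(E,\delta)$ over all $E$ and all ergodic potentials bounded by $\lambda$. The best asymptotic constant in (2) is $\log\lambda+O_d(1)$.

**Theorem 4.** *For $d\ge1$ and $\lambda>3d$,*
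$$\log\Big(\frac\lambda d-2\Big)\le\liminf_{\delta\to0}\mathcal M_d(\lambda,\delta)\log\frac1\delta\le\limsup_{\delta\to0}\mathcal M_d(\lambda,\delta)\log\frac1\delta\le\log(2\lambda+4d).$$

*Remark 1.* In [GK], property (3) holds at every point of the spectrum. For $d\ge2$ this is impossible in general, because (2) improves to exponent $d$ at the two ends of the spectrum. See Section 6.

*Remark 2.* We do not prove Theorem 2(b) for small potentials. The lower bound in Theorem 3 is obtained along a sequence of scales, not at all scales.

We use without comment the basic properties of $\nu$, the Combes–Thomas estimate and the Thouless formula [AW], and one-dimensional Floquet theory [T, Ch. 7]. A proof of (1) is recalled in Appendix A.

## 2. The counterterm

### 2.1. An algebra of matrices

Let $\mathcal L$ be the closure in $\ell^\infty(\mathbb Z)$ of the real sequences whose period is a power of $2$. It is a shift-invariant algebra, and it contains the reciprocal of each element that is bounded away from zero. We identify sequences with diagonal matrices.

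For $s\ge0$, let $\mathcal A_s$ be the space of matrices $(A_{mn})_{m,n\in\mathbb Z}$ all of whose diagonals belong to $\mathcal L$ and for which
$$\|A\|_s:=\sum_{k\in\mathbb Z}e^{s|k|}\sup_m|A_{m,m+k}|<\infty.$$
This is a unital Banach algebra, and the norm increases with $s$.

**Proposition 1.** *There is an absolute constant $\kappa>0$ with the following property. Let $t\in\mathcal L$ with $0\le t\le1$, and let $N_j>0$, $j\ge0$, satisfy*
$$0<|m-n|<N_j\ \Longrightarrow\ |t_m-t_n|\ge2^{-j},\qquad B:=\sum_{j\ge0}\frac1{N_j}<\infty.\tag{4}$$
*Let $P(z)=\sum_{i\ge0}P_iz^i$ with $\sum_i4^i\|P_i\|_{4B+1}\le\kappa$. Then there are $g\in\mathcal L$ and $\Phi\in\mathcal A_1$ such that $\|g\|_\infty\le2$, $\|\Phi-I\|_1\le\frac12$, and*
$$\big(t_n+P(t_n)-g\big)\Phi e_n=0\qquad\text{for all }n\in\mathbb Z.\tag{5}$$

Note that (4) forces the $t_n$ to be distinct. For constant $P$, Proposition 1 is a quantitative form of the inverse theorem of [C, P1]. We prove it by a linearly convergent scheme in the style of Rüssmann; see [P2].

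### 2.2. Proof of Proposition 1

Throughout, $C$ and the implied constants are absolute, and $\kappa$ is small. For $s\le4B+1$ and $\|A\|_s\le2$, set $\mathcal P(A)=\sum_iP_iA^i$. On this ball, $\mathcal P$ and its first two derivatives have norm at most $\kappa$.

Let $D=\operatorname{diag}(t)$. It suffices to solve
$$A+\mathcal P(A)=g,\qquad A=\Phi D\Phi^{-1},\tag{6}$$
since applying (6) to $\Phi e_n$ gives (5).

Put $s_0=4B+1$ and $s_{j+1}=s_j-4/N_j$, so that $s_j\ge1$ for all $j$. We construct $\Phi_j$ and $g_j$ such that, with $A_j=\Phi_jD\Phi_j^{-1}$ and $R_j=A_j+\mathcal P(A_j)-g_j$,
$$\|\Phi_j-I\|_{s_j}\le8\kappa(1-2^{-j}),\qquad\|R_j\|_{s_j}\le\kappa4^{-j}.\tag{7}$$
The first bound implies $\|A_j\|_{s_j}\le2$. Start with $\Phi_0=I$ and $g_0=t$.

Assume (7) at step $j$. The linear map
$$\mathcal T(Y)=\big(\mathrm{Id}+\mathcal P'(A_j)\big)\big(\Phi_jY\Phi_j^{-1}\big)$$
is within $C\kappa$ of the identity on $\mathcal A_s$ for every $s\le s_j$. Write $Y=Q+\varrho$, with $Q$ off-diagonal and $\varrho$ diagonal. Then $Y\mapsto\mathcal T(Q)+\varrho$ is also within $C\kappa$ of the identity. We can therefore solve
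$$\mathcal T(Q)+\varrho=-R_j,\qquad\|Q\|_{s_j}+\|\varrho\|_\infty\le2\kappa4^{-j}.\tag{8}$$

Split $Q=Q^<+Q^\ge$ according to whether $|m-n|<N_j$. Define
$$X_{mn}=\frac{Q_{mn}}{t_n-t_m}\quad\text{if }0<|m-n|<N_j,\qquad X_{mn}=0\quad\text{otherwise}.$$
Then $XD-DX=Q^<$, and $\|X\|_{s_j}\le2\kappa2^{-j}$ by (4). Set
$$\Phi_{j+1}=\Phi_j(I+X),\qquad g_{j+1}=g_j-\varrho.$$
Since $\|\Phi_{j+1}-\Phi_j\|_{s_j}\le4\kappa2^{-j}$, the first bound in (7) holds at step $j+1$, even in the norm $\|\cdot\|_{s_j}$. Moreover,
$$A_{j+1}-A_j=\Phi_jQ^<(I+X)^{-1}\Phi_j^{-1}.$$
Taylor's formula and (8) give, with errors measured in $\mathcal A_{s_j}$,
$$R_{j+1}=R_j+\varrho+\mathcal T(Q^<)+O\big(\|Q\|\|X\|+\|Q\|^2\big)=-\mathcal T(Q^\ge)+O(\kappa\|Q\|).$$
Now $\|Q^\ge\|_{s_{j+1}}\le e^{-4}\|Q\|_{s_j}$, so
$$\|R_{j+1}\|_{s_{j+1}}\le(2e^{-4}+C\kappa)\,2\kappa4^{-j}\le\kappa4^{-j-1}.$$

This closes the induction. The sequences $\Phi_j$ and $g_j$ converge in $\mathcal A_1$ and $\mathcal L$ to a solution of (6), with $\|\Phi-I\|_1\le8\kappa$ and $\|g-t\|_\infty\le3\kappa$. ∎

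## 3. Levels near arithmetic progressions

### 3.1. The prescribed levels

Every integer has a unique finite expansion
$$n=\sum_{l\ge0}a_l(n)(-2)^l,\qquad a_l(n)\in\{0,1\}.$$
The word $(a_0,\dots,a_{k-1})$ determines, and is determined by, $n$ modulo $2^k$.

Call a sequence $b=(b_k)_{k\ge1}$ of nonnegative integers *admissible* if $\sum_kb_k2^{-k}\le1$. For such $b$ define
$$r_l=l+1+b_1+\dots+b_l,\qquad t_n=\sum_{l\ge0}a_l(n)2^{-r_l}.\tag{9}$$
Then $t\in\mathcal L$ and $0\le t\le1$. For $b=0$ this is essentially an example from [P1]. A large value of $b_k$ pushes all the $t_n$ very close to the progression $2^{-r_{k-1}}\mathbb Z$.

**Lemma 1.** *For every admissible $b$, the sequence (9) satisfies (4) with $B\le24$.*

*Proof.* Write $\omega_l=2^{-r_l}$, so that $\omega_{l+1}\le\omega_l/2$. We claim that, for $k\ge1$,
$$m\ne n,\quad|t_m-t_n|<\omega_{k-1}\quad\Longrightarrow\quad|m-n|\ge2^{k-3}.\tag{10}$$

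Order the words of length $k$ lexicographically. Passing from a word to its successor increases $\sum_{l<k}a_l\omega_l$ by
$$\omega_i-\sum_{i<l<k}\omega_l\ge\omega_{k-1},$$
where $i$ is the first position that changes. The remaining digits contribute between $0$ and $\omega_{k-1}$. Under the hypothesis of (10), the words of $m$ and $n$ are therefore equal or consecutive.

If they are equal, then $2^k$ divides $m-n$. If they are consecutive, then
$$m-n\equiv\pm\Big((-2)^i-\sum_{i<l<k}(-2)^l\Big)\pmod{2^k}.$$
In particular $2^i$ divides $m-n$, which settles the case $i\ge k-2$. Summing the geometric series gives $3(m-n)=\pm5\cdot2^i+2^kz$ with $z\in\mathbb Z$. Here $z\ne0$, because $3$ does not divide $5\cdot2^i$. For $i\le k-3$ we get $3|m-n|\ge2^k-5\cdot2^{k-3}=3\cdot2^{k-3}$. This proves (10).

Let $k(j)=\#\{l\ge0:r_l\le j\}$ and $N_j=2^{k(j)-3}$. The implication in (4) is vacuous for $j=0$ and follows from (10) for $j\ge1$. Each value $k\ge1$ of $k(j)$ is taken $1+b_k$ times. Hence
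$$B=8\Big(1+\sum_{k\ge1}(1+b_k)2^{-k}\Big)\le24.\qquad∎$$

Let $\mu_b$ be the limiting distribution of $t_{n_1}+\dots+t_{n_d}$ as $n$ ranges over large cubes of $\mathbb Z^d$. It is a probability measure on $[0,d]$, obtained by making all the digits independent and uniform.

**Lemma 2.** *(a) For each $k\ge1$, the measure $\mu_b$ is carried by at most $d\,2^{r_{k-1}}$ subintervals of $[0,d]$, each of length at most $d\,2^{-b_k}$.*

*(b) Given $h$ as in Theorem 2 and $\eta>0$, there is an admissible $b$ such that the image $\mu$ of $\mu_b$ under $y\mapsto\eta y$ satisfies $\limsup_{\delta\to0}\mu(E,\delta)/h(\delta)=\infty$ for $\mu$-almost every $E$.*

*Proof.* (a) The first $k$ digits of the $d$ summands contribute a point of $2^{-r_{k-1}}\mathbb Z\cap[0,d)$. The others contribute between $0$ and $d\,2^{1-r_k}\le d\,2^{-b_k}$.

(b) We choose $\delta_i\downarrow0$ inductively. Let $\beta_i=\lceil\log_2(d\eta/\delta_i)\rceil$, and let $k_i$ be the least integer with $2^{k_i}\ge2^i\beta_i$. We take $\delta_i$ small enough that $\beta_i\ge1$ and $k_i>k_{i-1}$. Set $b_{k_i}=\beta_i$, and $b_k=0$ for all other $k$. Then $b$ is admissible.

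By (a), $\mu$ is carried by at most
$$n_i=d\,2^{k_i+\beta_1+\dots+\beta_{i-1}}\le C_i\log(1/\delta_i)$$
intervals of length at most $\delta_i$. The constant $C_i$ depends on the earlier choices but not on $\delta_i$. We may therefore also require $n_ih(\delta_i)\le4^{-i}$.

Those intervals whose mass is at most $2^ih(\delta_i)$ have total mass at most $2^{-i}$. By the Borel–Cantelli lemma, $\mu$-almost every $E$ satisfies $\mu(E,\delta_i)>2^ih(\delta_i)$ for all large $i$. ∎

### 3.2. Separable potentials

**Lemma 3.** *Let $t$ be given by (9), let $\eta>0$ and $M\in\mathbb N$, and let $v_1,\dots,v_d$ be limit-periodic on $\mathbb Z$. Suppose that $\Delta+v_i$ has normalized eigenvectors $\psi_{i,n}$, $n\in\mathbb Z$, with eigenvalues $E_i+\eta t_n$ and*
$$|\psi_{i,n}(x)|\le Ce^{-c|x-Mn|}.\tag{11}$$
*Then the density of states of $V(x)=\sum_iv_i(x_i)$ is at least $M^{-d}$ times the image of $\mu_b$ under $y\mapsto\sum_iE_i+\eta y$.*

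*Proof.* The $t_n$ are distinct, so the tensor products $\Psi_n=\psi_{1,n_1}\otimes\dots\otimes\psi_{d,n_d}$ are orthonormal eigenvectors of $H$. Let $\Lambda_L=[-L,L]^d\cap\mathbb Z^d$. For continuous $\varphi\ge0$,
$$\sum_{x\in\Lambda_L}\langle e_x,\varphi(H)e_x\rangle\ge\sum_{n\in\mathbb Z^d}\varphi\Big(\sum_i(E_i+\eta t_{n_i})\Big)\|1_{\Lambda_L}\Psi_n\|^2.$$
By (11), the last factor tends to $1$ uniformly for $Mn\in\Lambda_{L-\sqrt L}$. Divide by $|\Lambda_L|$ and let $L\to\infty$. ∎

### 3.3. Realization at weak coupling

We now realize the prescribed levels as impurity levels in a small spectral gap.

**Proposition 2.** *Given $W$, $E_0$ and $\varepsilon$, there are $\eta\in(0,1/d]$ and a common period $M$ of the components of $W$ with the following property. For every admissible $b$ and every $y_0\in[0,d]$ there is a potential $V$ such that:*

- *$\|V-W\|_\infty\le\varepsilon$;*
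- *$V$ is a uniform limit of potentials with periods $M2^l$ in every coordinate;*
- *$\nu$ is at least $M^{-d}$ times the image of $\mu_b$ under $y\mapsto E_0+\eta(y-y_0)$.*

*Proof.* Write $W=\sum_iw_i(x_i)$ and $E_0=\sum_iE_i$, with $E_i$ in the spectrum of $\Delta+w_i$. Put $\varepsilon'=\varepsilon/(4d)$. In the first three steps we work in one coordinate and drop the index $i$.

*Step 1: a gap near $E$.* Regard $w$ as $p$-periodic, with $p$ a large multiple of its period, and let $\mathcal D$ be its discriminant. The solutions of $\mathcal D=\pm2$ become dense in the spectrum as $p\to\infty$. Choose one of them, $E'$, with $|E'-E|<\varepsilon'/2$.

Suppose that $\mathcal D'(E')=0$. Then the monodromy matrix at $E'$ is $\pm I$. Hence the characteristic polynomial $S$ of the restriction of $\Delta+w$ to $\{1,\dots,p-1\}$ vanishes at $E'$, and this zero is simple. Adding a small constant $\alpha\ne0$ to $w$ on $p\mathbb Z$ replaces $\mathcal D$ by $\mathcal D-\alpha S$.

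In either case, we obtain a $p$-periodic $\tilde w$ with $\|\tilde w-w\|_\infty\le\varepsilon'/2$ whose discriminant satisfies $\mathcal D(E')=\pm2$ and $\mathcal D'(E')\ne0$. Thus $E'$ borders the resolvent set of $\tilde H=\Delta+\tilde w$. On the resolvent set,
$$\sum_{x=1}^p\langle e_x,(z-\tilde H)^{-1}e_x\rangle=\pm\frac{\mathcal D'(z)}{\sqrt{\mathcal D(z)^2-4}},$$
which is unbounded as $z\to E'$. We can therefore fix a site $x_0$ and a real $E^*$ in the resolvent set, with $|E^*-E|\le\varepsilon'$, such that
$$G(z):=\langle e_{x_0},(z-\tilde H)^{-1}e_{x_0}\rangle$$
satisfies $|G(E^*)|\ge4/\varepsilon'$. Since $G'(E^*)<0$, the function $q=1/G$ satisfies $|q(E^*)|\le\varepsilon'/4$ and $q'(E^*)>0$.

*Step 2: the pencil.* For a multiple $M$ of $p$, define the isometry $\iota e_n=e_{x_0+Mn}$ and set
$$F(z)=\iota^*(z-\tilde H)^{-1}\iota.$$
This matrix has constant diagonals, and its main diagonal is $G(z)$. By the Combes–Thomas estimate, $|F(z)_{mn}|\le Ce^{-cM|m-n|}$ on a small disc around $E^*$. Hence
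$$\|F(z)^{-1}-q(z)I\|_{97}\to0\qquad(M\to\infty)$$
uniformly on that disc, in the complexification of $\mathcal A_{97}$.

Define $P$ by
$$\zeta+P(\zeta)=\frac{F(E^*+\eta\zeta)^{-1}-q(E^*)}{\eta\,q'(E^*)},\qquad|\zeta|\le8.$$
Its Taylor coefficients are real. For fixed small $\eta$ we have $\|P(\zeta)\|_{97}\le C\eta+o(1)$ as $M\to\infty$.

Choose $\eta\le\min(\varepsilon',1/d)$ so small that $C\eta\le\kappa/4$ and $2\eta q'(E^*)\le\varepsilon'/4$. Then choose $M$ so large that $\|P(\zeta)\|_{97}\le\kappa/2$. Cauchy's estimates give $\sum_i4^i\|P_i\|_{97}\le\kappa$. The same $\eta$ and $M$ can be used in all $d$ coordinates, and they do not depend on $b$.

*Step 3: the eigenvectors.* By Lemma 1, $4B+1\le97$, so Proposition 1 applies. Set
$$\phi_n=\Phi e_n,\qquad z_n=E^*+\eta t_n,\qquad\tilde g=q(E^*)+\eta q'(E^*)g.$$
Then $\|\tilde g\|_\infty\le\varepsilon'/2$, and (5) reads $F(z_n)\tilde g\phi_n=\phi_n$.

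Let $u_n=(z_n-\tilde H)^{-1}\iota\tilde g\phi_n$. Then $\iota^*u_n=\phi_n$, and therefore
$$(\tilde H+\iota\tilde g\iota^*)u_n=z_nu_n.$$
The potential $v=\tilde w+\iota\tilde g\iota^*$ is within $\varepsilon'$ of $w$, and it is a uniform limit of potentials with periods $M2^l$. Also $\|u_n\|\ge|\phi_n(n)|\ge\frac12$ and $|\phi_n(m)|\le2e^{-|m-n|}$. Together with the Combes–Thomas estimate, this gives (11) for $u_n/\|u_n\|$.

*Step 4: conclusion.* Put
$$V(x)=\sum_iv_i(x_i)+\Big(E_0-\sum_iE_i^*-\eta y_0\Big).$$
Then $\|V-W\|_\infty\le3d\varepsilon'<\varepsilon$, and Lemma 3 gives the lower bound on $\nu$. ∎

## 4. Singularities at a fixed energy

### 4.1. Proof of Theorem 2

For (a), take $\eta$ from Proposition 2 and then $b$ from Lemma 2(b). Choose $y_0\in[0,d]$ such that the conclusion of Lemma 2(b) holds at $\eta y_0$. Proposition 2 gives the required potential.

For (b), let $\eta=2e^{97}/\kappa$ and take $b$ from Lemma 2(b). Apply Proposition 1 with $P=-\Delta/\eta$. Then $v=\eta g$ satisfies $\|v\|_\infty\le2\eta$ and
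$$(\Delta+v)\Phi e_n=\eta t_n\Phi e_n.$$
Apply Lemma 3 with $M=1$ to $V=\sum_iv(x_i)$. It shows that $\nu$ dominates the image of $\mu_b$ under $y\mapsto\eta y$. Both are probability measures, so they coincide, and Lemma 2(b) finishes the proof. ∎

### 4.2. Proof of Theorem 1

If statement 2 holds, then statement 1 follows from (1), since
$$\int_0^1\nu(E_0,\delta)\,\frac{d\delta}\delta=\int\log^+\frac1{|E_0-x|}\,d\nu(x)<\infty.$$
For the converse we build one potential for each scale and patch them together at random.

*One scale.* For $k\ge1$, take $b_k=2^k$ and all other entries of $b$ equal to zero. By Lemma 2(a), some interval of length at most $d\,2^{-2^k}$ has $\mu_b$-mass at least $1/(d\,2^k)$. Choose $y_0$ in it. Proposition 2 gives a potential $V_k$ within $\varepsilon$ of $W$ whose density of states satisfies
$$\nu_k(E_0,\delta_k)\ge c\,2^{-k},\qquad\delta_k=2^{-2^k},\qquad c=M^{-d}/d.\tag{12}$$

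Set $V_0=W$. All the $V_k$ extend continuously to the compact group $\mathbb G=(\varprojlim_l\mathbb Z/M2^l\mathbb Z)^d$, on which $\mathbb Z^d$ acts ergodically by translations. Write $V_{k,\omega}(x)=V_k(\omega+x)$ for $\omega\in\mathbb G$.

Let $\varphi_k:\mathbb R\to[0,1]$ be continuous, equal to $1$ within $\delta_k$ of $E_0$, and equal to $0$ beyond distance $2\delta_k$. Approximate $\varphi_k$ within $c\,2^{-k}/4$ by a polynomial on a fixed interval containing all the spectra involved. This yields increasing integers $R_k$ with the following property. If two potentials bounded by $\|W\|_\infty+\varepsilon$ agree on $\Lambda_{R_k}$, then their values of $\langle e_0,\varphi_k(H)e_0\rangle$ differ by at most $c\,2^{-k}/2$.

*Patching.* For $k\ge4$ let $p_k=8c^{-1}2^km(2\delta_{k-1})$. Since $m$ is nondecreasing,
$$2^{k-2}(\log2)\,m(2\delta_{k-1})\le\int_{2\delta_{k-1}}^{2\delta_{k-2}}m(\delta)\,\frac{d\delta}\delta.$$
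Hence $\sum_kp_k<\infty$. Fix $k_0\ge4$ with $\sum_{k\ge k_0}p_k\le3^{-d}/2$.

Let $\omega$ be Haar distributed on $\mathbb G$. Independently of $\omega$, let $\xi_k(y)$, for $k\ge k_0$ and $y\in\mathbb Z^d$, be independent Bernoulli variables with means $p_k/|\Lambda_{R_k}|$.

Let $K(x)$ be the largest $k$ such that $\xi_k(y)=1$ for some $y\in x+\Lambda_{2R_k}$. Almost surely there are finitely many such $k$. If there is no largest one, put $K(x)=0$. Define
$$V(x)=V_{K(x),\omega}(x).$$
This field is a factor of the product of an ergodic action and a Bernoulli shift, so it is ergodic. It lies within $\varepsilon$ of $V_{0,\omega}$, which is a translate of $W$.

Consider the following two independent events:

- $\xi_k(y)=1$ for some $y\in\Lambda_{R_k}$. This has probability at least $1-e^{-p_k}\ge p_k/2$.
- $\xi_j(y)=0$ for all $j>k$ and all $y\in\Lambda_{3R_j}$. This has probability at least $1-3^d\sum_{j>k}p_j\ge\frac12$.

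On their intersection, $V=V_{k,\omega}$ on $\Lambda_{R_k}$. The intersection is independent of $\omega$, and $\varphi_k\ge0$. By (12),
$$\nu(E_0,2\delta_k)\ge\int\varphi_k\,d\nu\ge\frac{p_k}4\Big(\int\varphi_k\,d\nu_k-\frac c2\,2^{-k}\Big)\ge m(2\delta_{k-1}).$$
Thus $\nu(E_0,\delta)\ge m(\delta)$ whenever $2\delta_k\le\delta\le2\delta_{k-1}$ and $k\ge k_0$. ∎

## 5. Layered potentials

We now take
$$V(x)=f(x_1+\dots+x_d)$$
and write $\nu_f$ for the density of states. Use the coordinates $s=x_1+\dots+x_d$ and $x_2,\dots,x_d$, and take the Fourier transform in the last $d-1$ of them. The hopping from $s$ to $s+1$ becomes $1+e^{i\theta_2}+\dots+e^{i\theta_d}$, and a diagonal unitary removes its phase. Consequently
$$\nu_f=\int\nu_{\tau,f}\,d\rho(\tau).\tag{13}$$
Here $\nu_{\tau,f}$ is the density of states of $\tau\Delta+f$ on $\mathbb Z$, and $\rho$ is the law of $|1+e^{i\theta_2}+\dots+e^{i\theta_d}|$. For $d\ge2$ the support of $\rho$ is $[0,d]$.

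We need levels that do not move with $\tau$. If $f$ is odd, the involution $u(s)\mapsto(-1)^su(-s)$ anticommutes with $\tau\Delta+f$. It pins a level at zero, as for the domain-wall states of Jackiw and Rebbi [JR].

For odd $L=2\ell+1$, let $\sigma_L$ be the $L$-periodic odd function with $\sigma_L(s)=\operatorname{sgn}s$ for $|s|\le\ell$.

### 5.1. Proof of Theorem 4

The spectrum has diameter at most $R=2\lambda+4d$. If $[E-\delta,E+\delta]$ meets the spectrum, apply (1) at a point of the intersection. This gives
$$0\le\nu(E,\delta)\log(2\delta)+\big(1-\nu(E,\delta)\big)\log R,$$
and the upper bound follows.

For the lower bound take $f=\lambda\sigma_L$ with $L\ge3$. The $L\times L$ Floquet matrices $H(\theta)$ of $\tau\Delta+f$ satisfy
$$\det\big(E-H(\theta)\big)=Q(E)-2\tau^L\cos\theta.$$
The polynomial $Q$ is unchanged by reflecting $f$. It becomes $(-1)^LQ(-E)$ when $f$ is replaced by $-f$. Since $f$ and $L$ are odd, $Q(0)=0$, and so $|\det H(\theta)|\le2d^L$.

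By the min–max principle, $L-1$ eigenvalues of $H(\theta)$ have modulus at least $\lambda-2d$. The remaining one therefore has modulus at most
$$\delta_L=2d\,(\lambda/d-2)^{1-L}.$$
By (13), $\nu_f(0,\delta_L)\ge1/L$. Given $\delta$, take the least odd $L\ge3$ with $\delta_L\le\delta$. ∎

### 5.2. Proof of Theorem 3

We may assume $\lambda\le1$. Let $J=[\lambda/32,\lambda/16]$, so that $\rho(J)>0$. For periodic $f$, let
$$\gamma(\tau,f,E)=\int\log|E-x|\,d\nu_{\tau,f}(x)-\log\tau$$
be the Lyapunov exponent of $\tau\Delta+f$, and put
$$\Gamma_f(E)=\frac1{\rho(J)}\int_J\gamma(\tau,f,E)\,d\rho(\tau).$$
The function $\Gamma_f$ is continuous, and it is even when $f$ is odd. As in [A], we concatenate long stretches of shifted potentials while keeping the Lyapunov exponent large.

**Lemma 4.** *Let $f$ be odd and periodic with odd period $p$. Let $\eta>0$ satisfy $\|f\|_\infty+\eta\le\lambda$ and $\Gamma_f(\eta)>2$. For odd multiples $L$ of $p$, set $f^L=f+\eta\sigma_L$. Then:*

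*(a) $\nu_{f^L}\to\frac12(\nu_{f+\eta}+\nu_{f-\eta})$ weakly as $L\to\infty$;*

*(b) given $a>0$, for all large $L$ there is $\eta'\in(0,a)$ with $\Gamma_{f^L}(\eta')>2$;*

*(c) for all large $L$, $\nu_{f^L}(0,e^{-L/2})\ge\rho(J)/(5L)$.*

*Proof.* Moments of the density of states are averages of local functions of the potential. Hence $\nu_{\tau,f^L}\to\frac12(\nu_{\tau,f+\eta}+\nu_{\tau,f-\eta})$ weakly for each $\tau$. Integrating in $\tau$ proves (a).

For (b), decrease $a$ until $\frac12\big(\Gamma_f(E-\eta)+\Gamma_f(E+\eta)\big)>2$ on $[0,a]$. The function $x\mapsto\int_0^a\log|E-x|\,dE$ is continuous. Therefore $\int_0^a\Gamma_{f^L}(E)\,dE$ converges to a limit larger than $2a$, which proves (b).

For (c), put $\gamma_\tau=\gamma(\tau,f+\eta,0)$. Its average over $J$ is $\Gamma_f(-\eta)>2$. The norm of the transfer matrices gives $\gamma_\tau\le\log(1+\lambda/\tau)<5$ on $J$. So $\gamma_\tau>1$ on a subset of $J$ of $\rho$-measure at least $\rho(J)/4$.

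Fix such a $\tau$. Let $\psi\ne0$ be the Floquet solution of $(\tau\Delta+f+\eta)\psi=0$ with $|\psi(s)|\le C_\tau e^{-\gamma_\tau s}$ for $s\ge0$. Define $u$ on $\{-\ell,\dots,\ell\}$ by
$$u(s)=\psi(s),\quad u(-s)=(-1)^s\psi(s)\quad(0\le s<\ell),\qquad u(\pm\ell)=0.$$
The equation $(\tau\Delta+f^L)u=0$ holds for $1\le s\le\ell-2$, and at the reflected sites by symmetry. It also holds at $s=0$, since $f^L(0)=0$ and $u(1)+u(-1)=0$.

Thus every Floquet matrix of $\tau\Delta+f^L$ satisfies
$$\|H(\theta)u\|\le C'_\tau e^{-\gamma_\tau\ell}\|u\|\le e^{-L/2}\|u\|$$
once $L\ge L(\tau)$. It follows that $\nu_{\tau,f^L}(0,e^{-L/2})\ge1/L$. For large $L$ this holds on a set of $\tau$ of measure at least $\rho(J)/5$, and (13) gives (c). ∎

We now iterate the lemma. Start with $f_0=0$, $\eta_1=\lambda/2$ and $\delta_0=1$. Then $\Gamma_{f_0}(\eta_1)\ge\operatorname{arccosh}4>2$.

Given $f_{k-1}$ and $\eta_k$, set
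$$f_k=f_{k-1}+\eta_k\sigma_{L_k},\qquad\delta_k=e^{-L_k/2}.$$
By Lemma 4 we can take $L_k\ge k$ so large that the following hold:

- $\nu_{f_k}(0,\delta_k)\ge\rho(J)/(5L_k)$;
- $\Gamma_{f_k}(\eta_{k+1})>2$ for some $0<\eta_{k+1}<\frac12\min(\eta_k,\delta_{k-1})$;
- if $k\ge2$, then $\nu_{f_k}(\eta_k,2\delta_{k-1})\ge\frac13\nu_{f_{k-1}}(0,\delta_{k-1})$.

Since $\sum_k\eta_k\le\lambda$, the induction continues. The limit $f=\lim f_k$ is limit-periodic with $\|f\|_\infty\le\lambda$, and $\|f-f_k\|_\infty\le2\eta_{k+1}\le\delta_{k-1}$. By the min–max principle,
$$\nu_f(\eta_k,3\delta_{k-1})\ge\nu_{f_k}(\eta_k,2\delta_{k-1})\ge\frac{\rho(J)}{15L_{k-1}}=\frac{\rho(J)}{30\log(1/\delta_{k-1})}.$$
The upper limit in Theorem 3 is therefore at least $\rho(J)/30$. ∎

## 6. Comparison with the one-dimensional case

Two elementary facts explain the form of our results for $d\ge2$.

First, no separable potential satisfies the conclusion of Theorem 3. For such a potential $\nu=\nu_1*\nu_2$, and both factors have finite logarithmic energy by (1). Partition $\mathbb R$ into intervals $I_j$ of length $\delta$. The Cauchy–Schwarz inequality gives
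$$\sup_E\nu(E,\delta)\le C\prod_{i=1}^2\Big(\sum_j\nu_i(I_j)^2\Big)^{1/2}.$$
Each sum is at most $(\nu_i\otimes\nu_i)\{|x-y|\le\delta\}=o(1/\log(1/\delta))$.

Second, "almost every" cannot be replaced by "every" in Theorem 2(b). This follows from the standard ground-state representation.

**Proposition 3.** *Let $V$ be ergodic with $\|V\|_\infty\le\lambda$, and let $E_\pm$ be the maximum and minimum of the spectrum. Then, for $0<\delta\le\frac12$,*
$$\nu(E_\pm,\delta)\le C(d,\lambda)\,\big(\log(1/\delta)\big)^{-d}.$$

*Proof.* Conjugating by $(-1)^{x_1+\dots+x_d}$ and replacing $V$ by $-V$ reduces the claim to $E_+$. Fix $E\in(E_+,E_++1)$ and let $\phi=(E-H)^{-1}e_0$. The Neumann series in $H+\|H\|$ shows that $\phi>0$. Since $(E-H)\phi\ge0$, neighbouring values of $\phi$ have ratio at most $K=2\lambda+2d+1$. Also, for finitely supported $u=\phi\chi$,
$$\langle u,(E-H)u\rangle\ge\sum_{\{x,y\}:\,|x-y|=1}\phi(x)\phi(y)\,|\chi(x)-\chi(y)|^2.\tag{14}$$

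Let $\mathcal C$ be a cube of side $R$ and let $x_0\in\mathcal C$. On $\mathcal C$, the function $\phi$ varies by a factor of at most $K^{dR}$. If $u$ is orthogonal to $\phi1_{\mathcal C}$, then
$$\sum_{\mathcal C}|u|^2\le\sum_{\mathcal C}\phi^2|\chi-\chi(x_0)|^2\le e^{CR}\sum_{\{x,y\}\subset\mathcal C,\ |x-y|=1}\phi(x)\phi(y)\,|\chi(x)-\chi(y)|^2.$$
The last step joins each site to $x_0$ by a path of length at most $dR$.

By (14) and the min–max principle, the restriction of $H$ to a box tiled by $n$ such cubes has at most $n$ eigenvalues above $E-e^{-CR}$. Let the box grow, and then let $E\downarrow E_+$. We obtain
$$\nu\big((E_+-e^{-CR},E_+]\big)\le R^{-d}$$
for every integer $R\ge1$, which is the claim. ∎

## Appendix A. The Craig–Simon inequality

For completeness we prove (1). Let $L\ge3$, and let $H_{L,\theta}$ be the restriction of $H$ to $\{1,\dots,L\}^d$, made periodic in the first coordinate, with each hop in that direction multiplied by $e^{\pm i\theta}$ according to its orientation.

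Fix $z\notin\mathbb R$. Then $\det(z-H_{L,\theta})$ is a trigonometric polynomial in $\theta$ of degree $L^d$. Its leading coefficient is $\pm1$, because only the cyclic shift in the first coordinate contributes to it. Jensen's formula gives
$$\frac1{2\pi}\int_0^{2\pi}\log|\det(z-H_{L,\theta})|\,d\theta\ge0.$$

After a diagonal unitary conjugation, $H_{L,\theta}$ differs from the Dirichlet restriction of $H$ by a matrix of rank $O(L^{d-1})$ and bounded norm. Hence, almost surely and uniformly in $\theta$,
$$L^{-d}\log|\det(z-H_{L,\theta})|\to\int\log|z-x|\,d\nu(x).$$
The limit is therefore nonnegative. Letting $\operatorname{Im}z\downarrow0$ and using monotone convergence proves (1). ∎
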